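\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\FF}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\acl}{acl}

\title{Elekes--Szab\'o over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Elekes--Szab\'o theorem from characteristic zero to all fields. A surface that is not a cylinder and has nearly $N^2$ points in an $N\times N\times N$ grid comes either from a one-dimensional algebraic group or from a subfield with about $N$ elements. In particular, the Elekes--R\'onyai theorem holds in $\FF_p$ for all sets of size $o(p)$. For varieties of any dimension, we show that finite subfields are the only obstruction to modularity, which confirms a conjecture of Hrushovski for subsets of the line. The proof uses the handicap method from the joints problem to locate a power of Frobenius, and then recovers its fixed field from the grid.
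\end{abstract}

\maketitle

\section{Introduction}

Elekes and R\'onyai~\cite{ER} showed that a real polynomial $f(x,y)$ takes superlinearly many values on $N\times N$ grids, unless
\begin{equation}\label{eq:special}
f(x,y)=g(u(x)+v(y))\quad\text{or}\quad f(x,y)=g(u(x)v(y))
\end{equation}
for some polynomials $g,u,v$. Arithmetic and geometric progressions show that both exceptions are needed. Elekes and Szab\'o~\cite{ES} extended the theorem to surfaces in $\mathbb C^3$, where the exceptions come from algebraic groups. Raz, Sharir, and de Zeeuw~\cite{RSZ} obtained an explicit exponent, and Bays and Breuillard~\cite{BB} treated varieties of any dimension. These proofs rest on incidence bounds of Szemer\'edi--Trotter type, obtained using real topology.

In positive characteristic there is a further obstruction: every polynomial over $\FF_q$ maps $\FF_q\times\FF_q$ into $\FF_q$. Hrushovski~\cite[Section 5]{Hru} conjectured that finite subfields are the only new obstruction (see also the discussion in~\cite{BM}). We prove this when the sides of the grid are sets of field elements. Over prime fields, the result takes the following form.

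\begin{theorem}\label{thm:ER}
Let $f\in\FF_p[x,y]$ have degree at most $d$, and suppose that it is not of the form \eqref{eq:special} over $\Fb_p$. Then all $A,B\subset\FF_p$ of size $N\ge1$ satisfy
\[
|f(A,B)|\ge c_dN\min\{N,p/N\}^{c},
\]
where $c>0$ is absolute and $c_d>0$ depends only on $d$.
\end{theorem}

Earlier results in positive characteristic restrict the sets, the field, or the polynomial. Following Bukh and Tsimerman~\cite{BT}, Tao~\cite{Tao} treated all polynomials in large characteristic, for subsets of $\FF_q$ of size at least about $q^{15/16}$. Bays and Martin~\cite{BM} proved incidence bounds for all algebraic relations over fields that admit a valuation with finite residue field, such as $\FF_p(t)$ (see also Tartarotti~\cite{Tar}). For small subsets of finite fields, the sum-product theorem of Bourgain, Katz, and Tao~\cite{BKT} and its successors apply to polynomials that can be encoded by lines or planes, e.g.,~\cite{Bou,PVZ,Zhi}. Recently Lewko~\cite{Lew} and Miao and Xie~\cite{MX} proved the sharp Szemer\'edi--Trotter bound for lines over prime fields (see also~\cite{Yu}). Lewko's bound for $m$ points and $n$ lines holds over every field, but it contains the term $mn/p$, and so gives nothing when $p$ is small.

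Our argument starts from Lewko's auxiliary polynomial. In place of his multiplicity lemma, which requires the degree to be less than $p$, we prove a vanishing lemma valid in every characteristic. Its proof uses the priority orders and handicaps that Tidor, Yu, and Zhao~\cite{TYZ} introduced for joints of varieties. We then show that the exceptional case of this lemma forces a subfield.

We now state the results in increasing generality. Throughout, $\FF$ is an arbitrary field, and varieties are defined over its algebraic closure $\Fb$. In Theorems \ref{thm:ES}--\ref{thm:var}, $C$ is a sufficiently large absolute constant, and we assume that
\[
K_0(d)\le K\le N^{1/C}
\]
for a sufficiently large $K_0(d)$. A \emph{correspondence} is an irreducible plane curve other than a horizontal or vertical line.

\subsection{Surfaces}

An irreducible surface $V\subset\Fb^3$ \emph{comes from a group} if the following holds over some algebraically closed field $L\supset\Fb$. There is a connected one-dimensional algebraic group $G$ such that the coordinates of a generic point of $V$ are interalgebraic over $L$ with points $g$, $h$, and $g+h$ of $G$, respectively.

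\begin{theorem}[Elekes--Szab\'o over any field]\label{thm:ES}
Let $V\subset\Fb^3$ be an irreducible surface of degree at most $d$ whose equation involves all three variables. Suppose that $V$ has at least $N^2/K$ points in $A_1\times A_2\times A_3$, where the sets $A_i\subset\FF$ have size at most $N$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $V$ comes from a group.
\item[(b)] $\FF$ has a finite subfield $\FF_q$ with $K^{-C}N\le q\le K^CN$. Moreover, there are correspondences $\Gamma_1,\Gamma_2,\Gamma_3$ and a surface $V'$ defined over $\FF_q$, all of degree $O_d(1)$, such that for at least $K^{-C}N^2$ of the grid points $a\in V$ there is $t\in V'(\FF_q)$ with $(a_i,t_i)\in\Gamma_i$ for $i=1,2,3$.
\end{enumerate}
\end{theorem}

\subsection{Families of curves}

For a tuple $x$ in an extension of $\Fb$, write $\acl(x)$ for the algebraic closure of $\Fb(x)$. Write $\dim$ for transcendence degree over $\Fb$.

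An irreducible hypersurface $Z\subset\Fb^2\times\Fb^2$, with coordinates $x=(x_1,x_2)$ and $y=(y_1,y_2)$, is a family of curves in the $x$-plane parametrized by $y$. Call $Z$ \emph{degenerate} if its generic point satisfies $\acl(x)\cap\acl(y)\ne\Fb$. This says that the components of the curves depend on only one parameter.

\begin{theorem}[Main theorem]\label{thm:main}
Let $Z\subset\Fb^4$ be a nondegenerate irreducible hypersurface of degree at most $d$ whose equation involves all four variables. Suppose that $Z$ has at least $N^3/K$ points in $A_1\times A_2\times B_1\times B_2$, where the sets $A_i,B_i\subset\FF$ have size at most $N$. Then $\FF$ has a finite subfield $\FF_q$ with $K^{-C}N\le q\le K^CN$, and some correspondence of degree $O_d(1)$ has at least $K^{-C}N$ points in $B_1\times\FF_q$.
\end{theorem}

For the family of lines $x_2=y_1x_1+y_2$, this is a form of the sum-product theorem.

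\subsection{Varieties}

Call an irreducible variety \emph{modular} if any two subtuples $x,y$ of its generic point satisfy
\[
\dim x+\dim y=\dim(x,y)+\dim(\acl(x)\cap\acl(y)).
\]
In characteristic zero, varieties with nearly the maximum number of grid points are modular, and this is the source of the groups in~\cite{BB,Hru}. The next theorem is a finitary form of Hrushovski's conjecture for subsets of the line.

\begin{theorem}[Modularity or a subfield]\label{thm:var}
Let $V\subset\Fb^n$ be an irreducible variety with $n,\deg V\le d$. Suppose that $V$ has at least $N^{\dim V}/K$ points in $A^n$, where $A\subset\FF$ has size at most $N$. If $V$ is not modular, then $\FF$ has a finite subfield $\FF_q$ with $K^{-C}N\le q\le K^CN$, and some correspondence of degree $O_d(1)$ has at least $K^{-C}N$ points in $A\times\FF_q$.
\end{theorem}

\subsection{Constants and scope}

We do not optimize $c$ and $C$, and our exponents are much weaker than those known over $\mathbb C$. The papers~\cite{BB,ES} also allow the sides of the grid to be sets in general position in higher dimensional varieties. We do not treat that case.

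\subsection{Outline}

Section~\ref{sec:ideas} explains the method informally. Section~\ref{sec:vanish} proves the vanishing lemma, and Section~\ref{sec:jets} collects facts about power series expansions of curves. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and deduce the other theorems in Section~\ref{sec:deduce}.

\section{Key ideas}\label{sec:ideas}

\subsection{Points and lines}

Suppose that $N^2$ lines have nearly $N^3$ incidences with an $N\times N$ grid. Lewko~\cite{Lew} uses parameter counting to find a polynomial in the point and the slope that vanishes on all the lines. He then sets the slope equal to a transcendental $a$. In the coordinates $(x,b)=(x_1,x_2-ax_1)$, the result has degree about $N$. It vanishes to order about $N$ in the $x$-direction at about $N^2$ points, which have distinct $b$-coordinates.

These are $N^3$ conditions on $N^2$ coefficients, and in characteristic zero they cannot all hold. For the grid $\FF_q^2$ they do hold, for the polynomial
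\begin{equation}\label{eq:example}
b^q-b+(a^q-a)x^q.
\end{equation}

\subsection{Key idea I: handicaps locate a power of $p$}

As in~\cite{TYZ}, we run through the vanishing conditions in a priority order and keep those that are independent of the earlier ones. A suitable handicap gives every point its share of conditions. The auxiliary polynomial shows that few of the kept conditions have low order, so some point keeps a condition of order about $N$. On the other hand, the orders kept at a point are closed under decreasing their base-$p$ digits. These two facts are compatible only if some power $\sigma$ of $p$ is close to $N$.

\subsection{Key idea II: a Frobenius equation}

To order less than $\sigma$, the function $x^\sigma$ is constant. This lets us replace the auxiliary polynomial by one that depends on $x$ only through $x^\sigma$, and with low degree, as in \eqref{eq:example}. Its leading term at one rich curve gives a low degree equation $R(x,x^\sigma)=0$ that holds on a large part of a side of the grid.

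\subsection{Key idea III: the subfield consists of Taylor coefficients}

Frobenius now agrees on the grid with an algebraic map of low degree, which we can differentiate. A suitable Taylor coefficient of the curves through a fixed point then satisfies $(c-c')^q=\lambda(c-c')$ for any two of its values $c,c'$. So these values lie in an affine image of $\FF_q$. This step is modeled on the jet space argument of Pillay and Ziegler~\cite{PZ} for difference fields. The analogous trichotomy for difference fields of positive characteristic is due to Chatzidakis, Hrushovski, and Peterzil~\cite{CHP}.

\section{A vanishing lemma in every characteristic}\label{sec:vanish}

Let $L$ be a field. Let $S\subset L^2$ be a finite set of points $s=(x_s,b_s)$ \emph{with distinct second coordinates}. Fix a positive integer $n$ such that
\begin{equation}\label{eq:S}
|S|\ge n,\text{ and $x_s$ takes at most $n$ values, each at most $n$ times.}
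\end{equation}
Let $\Pi_k\subset L[x,b]$ be the space of polynomials of degree less than $k$ in each variable. Write $D_s^rf$ for the coefficient of $u^r$ in $f(x_s+u,b_s)$.

\subsection{Priority order and handicaps}

Fix an ordering of $S$. Following~\cite{TYZ}, a \emph{handicap} is a vector $\alpha\in\ZZ^S$. Its \emph{priority order} on $S\times\ZZ_{\ge0}$ sorts the pairs $(s,r)$ by the value of $r-\alpha_s$, with ties broken by the ordering of $S$.

Say that $(s,r)$ \emph{leads} $f$ if it is the first pair with $D_s^rf\ne0$. Let $\Lambda_s(\alpha,k)$ be the set of $r$ such that $(s,r)$ leads some $f\in\Pi_k$. Equivalently, the functional $D_s^r$ on $\Pi_k$ is not a linear combination of earlier ones. Thus $\Lambda_s(\alpha,k)\subset[0,k)$, and the selected functionals in any initial segment of the priority order form a basis for the span of that segment.

\subsection{How the selected conditions vary with the handicap}

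The next three lemmas are counterparts of the properties with the same names in~\cite{TYZ}. Write $e_s\in\ZZ^S$ for the indicator vector of $s$.

\begin{lemma}[Bounded domain]\label{lem:bounded}
Let $Q\subset S$, and suppose that $\alpha_s\ge\alpha_{s'}+n$ for all $s\in Q$ and $s'\notin Q$. Then $\sum_{s\in Q}|\Lambda_s(\alpha,n)|\ge|Q|n^2/|S|$.
\end{lemma}

\begin{proof}
The pairs $(s,r)$ with $s\in Q$ and $r<n$ precede all pairs at points outside $Q$. So the sum is the rank of the map $f\mapsto(f(\cdot,b_s))_{s\in Q}$ on $\Pi_n$. As the $b_s$ are distinct, this rank is $n\min\{n,|Q|\}$. Now use $|S|\ge\max\{n,|Q|\}$.
\end{proof}

\begin{lemma}[Monotonicity]\label{lem:mono}
If $s'\ne s$, then $\Lambda_s(\alpha+e_{s'},n)\subset\Lambda_s(\alpha,n)$.
\end{lemma}

\begin{proof}
Raising $\alpha_{s'}$ can only add to the predecessors of $(s,r)$.
\end{proof}

\begin{lemma}[Lipschitz continuity]\label{lem:lip}
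We have $\Lambda_s(\alpha+e_s,n)\subset\Lambda_s(\alpha,2n)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the product of $x-\xi$ over the first coordinates $\xi\ne x_s$ occurring in $S$, and of $b-b_{s'}$ over the $s'\ne s$ with $x_{s'}=x_s$. By \eqref{eq:S}, $\lambda\in\Pi_n$. It vanishes on $S\setminus\{s\}$ and not at $s$.

Suppose that $(s,r)$ leads $f\in\Pi_n$ for the handicap $\alpha+e_s$. Multiplying by $\lambda$ preserves the order of vanishing at $s$ in the $x$-direction, and raises it by at least one at every other point. Hence $(s,r)$ leads $\lambda f\in\Pi_{2n}$ for the handicap $\alpha$.
\end{proof}

We also need a fourth property, which resembles the $p$-adic criterion of St\"ohr and Voloch~\cite{SV}.

\begin{lemma}[Differentiation]\label{lem:diff}
If $r\in\Lambda_s(\alpha,k)$ and $\binom ri\ne0$ in $L$, then $i\in\Lambda_s(\alpha,k)$.
\end{lemma}

\begin{proof}
Suppose that $(s,r)$ leads $f\in\Pi_k$. Let $g\in\Pi_k$ be its Hasse derivative of order $r-i$ in $x$, so that $D_{s'}^{j}g=\binom{j+r-i}{j}D_{s'}^{j+r-i}f$. Adding $r-i$ to the second entry of every pair preserves the priority order. Hence $(s,i)$ leads $g$.
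\end{proof}

\subsection{Choosing the handicaps}

\begin{lemma}\label{lem:handicap}
There is a handicap $\alpha$ with $|\Lambda_s(\alpha,2n)|\ge n^2/|S|$ for every $s\in S$.
\end{lemma}

\begin{proof}
Put $w=n^2/|S|$ and start with $\alpha=0$. As long as some $s$ has $|\Lambda_s(\alpha+e_s,n)|<w$, replace $\alpha$ by $\alpha+e_s$. By Lemma~\ref{lem:mono}, once the handicap of $s$ has been raised, we have $|\Lambda_s(\alpha,n)|<w$ at all later times.

Suppose that the process never stops. Let $Q\ne\emptyset$ be the set of points whose handicaps are raised infinitely often. Eventually Lemma~\ref{lem:bounded} applies to $Q$ and gives $\sum_{s\in Q}|\Lambda_s(\alpha,n)|\ge w|Q|$, a contradiction. So the process stops, and then $|\Lambda_s(\alpha+e_s,n)|\ge w$ for all $s$. Apply Lemma~\ref{lem:lip}.
\end{proof}

\subsection{Vanishing lemma}

\begin{lemma}\label{lem:vanish}
Let $\Delta,m$ be positive integers, and assume \eqref{eq:S} with $n=5\Delta$. Suppose that a nonzero $f\in L[x,b]$ of degree at most $\Delta$ satisfies $D_s^rf=0$ for all $s\in S$ and $r<m$. Then
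\[
\frac{m|S|}{20\Delta^2}\le\sigma<10\Delta,
\]
where either $\sigma=1$, or $L$ has characteristic $p>0$ and $\sigma$ is a power of $p$.
\end{lemma}

\begin{proof}
Take $\alpha$ from Lemma~\ref{lem:handicap}, and put $\Lambda_s=\Lambda_s(\alpha,2n)$. The functionals $D_s^r$ with $r\in\Lambda_s\cap[0,m)$ are independent on $\Pi_{2n}$. They vanish on $f\cdot\Pi_{2n-\Delta}$, which has codimension at most $4n\Delta=20\Delta^2$. Hence some $s$ satisfies
\[
|\Lambda_s\cap[0,m)|\le\frac{20\Delta^2}{|S|}<\frac{n^2}{|S|}\le|\Lambda_s|.
\]
So $\Lambda_s$ contains some $r$ with $m\le r<2n$. Let $\sigma=1$ in characteristic zero, and otherwise let $\sigma$ be the largest power of $p$ not exceeding $r$. By Lucas's theorem, $\binom r{i\sigma}\ne0$ whenever $0\le i\sigma\le r$. By Lemma~\ref{lem:diff}, $\Lambda_s$ contains every multiple of $\sigma$ in $[0,m)$. Thus $m/\sigma\le20\Delta^2/|S|$.
\end{proof}

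\section{Derivatives along curves}\label{sec:jets}

From now on, constants in $O(\cdot)$ depend only on $d$. In this section, $Z=\{\Phi(x,y)=0\}\subset\Fb^4$, where $\Phi$ is irreducible of degree at most $d$ and its four partial derivatives are nonzero polynomials.

\subsection{Local coordinates}

Let $\zeta=(x,y)\in Z$ be a point with $\Phi_{x_2}(\zeta)\ne0$. There is a unique power series
\[
\gamma_\zeta(u)=\sum_{i\ge1}c_i(\zeta)u^i\quad\text{with}\quad\Phi(x_1+u,x_2+\gamma_\zeta(u),y)=0.
\]
It describes the branch at $x$ of the curve with parameter $y$. Exchanging the roles of $x$ and $y$ gives coefficients $c_i^*(\zeta)$, which describe the branch at $y$ of the dual curve $\Phi(x,\cdot)=0$.

\begin{lemma}\label{lem:degree}
The function $\Phi_{x_2}^{2i-1}c_i$ is given by a polynomial of degree $O(i)$ whose coefficients lie in the field generated by those of $\Phi$.
\end{lemma}

\begin{proof}
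Put $\delta=\Phi_{x_2}(\zeta)$, $u=\delta^2\tilde u$, and $\gamma_\zeta=\delta\tilde\gamma$. Dividing the defining equation by $\delta^2$ expresses $\tilde\gamma$ as a combination of monomials $\tilde u^a\tilde\gamma^b$ with $2a+b\ge2$. The coefficients are polynomials in $\zeta$ of degree at most some $E=O(1)$. By induction, the coefficient of $\tilde u^i$ in $\tilde\gamma$ is a polynomial of degree at most $(2i-1)E$.
\end{proof}

\subsection{Nondegenerate families}

For lines, $c_1$ is the slope, and it distinguishes the lines through a point. In general one needs higher coefficients. For example, the family $x_2=x_1+y_1+y_2+(x_1y_1)^p$ in characteristic $p$ has $\gamma_\zeta(u)=u+y_1^pu^p$.

\begin{lemma}\label{lem:criterion}
The hypersurface $Z$ is degenerate if and only if $c_1,\dots,c_{d^2}\in\acl(x)$ at its generic point $(x,y)$.
\end{lemma}

\begin{proof}
Let $X$ be the locus of $x$ over $\acl(y)$, that is, the component of $\Phi(\cdot,y)=0$ through $x$. Suppose that $e\in\acl(x)\cap\acl(y)$ is transcendental. The locus of $x$ over $\acl(e)$ is then an irreducible curve containing $X$, and so equals $X$. Hence $X$ and its branch at $x$ are defined over $\acl(x)$.

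Conversely, by B\'ezout's theorem, the equation of $X$ is, up to scaling, the only nonzero polynomial of degree at most $\deg X$ that vanishes to order greater than $d^2$ along the branch. So $X$ is defined over $\Fb(x,c_1,\dots,c_{d^2})$, and hence over $\acl(x)$. It is also defined over $\acl(y)$. It is not defined over $\Fb$, since $\dim x=2$. Thus some ratio of its coefficients is a transcendental element of $\acl(x)\cap\acl(y)$.
\end{proof}

\begin{lemma}\label{lem:good}
Let $Z$ be nondegenerate. There are $j\le d^2$ and a set of \emph{good} points of $Z$, whose complement lies in a surface of degree $O(1)$, with the following properties. No partial derivative of $\Phi$ vanishes at a good point. For each $x$ there is a polynomial $Q_x$ in two variables of degree $O(1)$ such that, as $\zeta=(x,y)$ ranges over the good points above $x$,
\begin{enumerate}
\item[(a)] $(c_1(\zeta),\dots,c_{j-1}(\zeta))$ takes $O(1)$ values;
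\item[(b)] $Q_x(c_j(\zeta),\cdot)$ is a nonzero polynomial with $y_1$ as a root;
\item[(c)] $c_j(\zeta)$ takes each value $O(1)$ times.
\end{enumerate}
The same holds with $x$ and $y$ exchanged, for some index $j^*$ and polynomials $Q_y^*$.
\end{lemma}

\begin{proof}
Let $j$ be minimal with $c_j\notin\acl(x)$ at the generic point. Each $c_i$ with $i<j$ is algebraic over $\Fb(x)$. Since $\dim Z=3$, the coordinate $y_1$ is algebraic over $\Fb(x,c_j)$. By Lemma~\ref{lem:degree} and B\'ezout's theorem, the irreducible polynomials expressing these relations have degree $O(1)$. Remove from $Z$ the zeros of their leading coefficients and of the partial derivatives of $\Phi$. This gives (a) and (b). At a good point, $(x,y_1)$ determines $y_2$ up to $d$ choices, so (c) follows. Now do the same with $x$ and $y$ exchanged.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Setup}\label{sec:setup}

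Write $X\lesssim Y$ if $X\le K^{C'}Y$ for an absolute constant $C'$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. Since $K\ge K_0(d)$, this notation absorbs factors $O(1)$. Since $N\ge K^C$, a quantity $\lesssim N^i$ is negligible compared with a quantity $\gtrsim N^{i+1}$. Each of the boundedly many times that we reapply a result, we may replace $K$ by an absolute power of $K$.

We often use the \emph{grid bound}, a standard consequence of B\'ezout's theorem: a variety of dimension $k$ and degree $D$ has at most $DN^k$ points in a grid whose sides have size at most $N$. For a polynomial or power series $g$ and a power $q$ of the characteristic, $g^{[q]}$ is obtained by raising each coefficient to the $q$-th power.

Let $Z=\{\Phi=0\}$ be as in Theorem~\ref{thm:main}. We may assume that all four partial derivatives of $\Phi$ are nonzero. Indeed, if $\Phi$ is a polynomial in the $p$-th power of a variable, we take that power as a new variable and replace the corresponding set by its $p$-th powers. The total power used is at most $d$, so the conclusion is unaffected.

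We may also assume that $\Phi$ has coefficients in $\FF$. The polynomials of degree at most $\deg\Phi$ that vanish on the grid points of $Z$ are cut out by linear equations over $\FF$, and by the grid bound they are all multiples of $\Phi$.

Let $I$ be the set of good grid points of $Z$, so that $|I|\ge N^3/2K$. For $(x,y)\in I$, exactly one component $\Gamma$ of the dual curve $\Phi(x,\cdot)=0$ passes through $y$. We say that $(x,y)$ \emph{belongs} to the pair $(x,\Gamma)$. There are at most $dN^2$ pairs. Discard those to which fewer than $N/K^2$ points belong, and delete these points from $I$. Let $\cP$ be the set of remaining pairs. Then $|I|\ge N^3/4K$ and $|\cP|\gtrsim N^2$.

A given curve $\Gamma$ has at most $dN$ grid points $y$. By the dual of Lemma~\ref{lem:good}(c), for each such $y$ there are $O(1)$ choices of $x$ with $(x,y)$ belonging to $(x,\Gamma)$. So $\Gamma$ occurs in $O(K^2)$ pairs of $\cP$. Hence $\gtrsim N^2$ distinct curves occur in $\cP$.

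\subsection{Parameter counting}

Put $m=\lfloor N/K^3\rfloor$ and $\Delta=\lceil K^5N\rceil$. The first lemma adapts Lewko's construction~\cite{Lew} from lines to curves.

\begin{lemma}\label{lem:aux}
There is a nonzero polynomial $f(x_1,y_1,y_2)$ of degree at most $\Delta$ such that
\begin{equation}\label{eq:contact}
f(x_1+u,y)\equiv0\pmod{u^m}\qquad\text{for all }(x,\Gamma)\in\cP\text{ and }y\in\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
Consider polynomials $F(x_1,x_2,y_1)$ of degree less than $K^4N$ in each $x_i$ and less than $m$ in $y_1$. Require that $\Phi(\cdot,y)$ divide $F(\cdot,y_1)$ for each $y\in B_1\times B_2$ with $\Phi(\cdot,y)\ne0$. This imposes $O(K^4N^3)$ linear conditions on at least $K^8N^2m$ coefficients, so there is a nonzero solution $F$.

Fix $(x,\Gamma)\in\cP$ and $i<m$. For $y\in\Gamma$, consider the coefficient of $u^i$ in
\[
F(x_1+u,x_2+\gamma_{(x,y)}(u),y_1).
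\]
By Lemma~\ref{lem:degree}, its product with $\Phi_{x_2}(x,y)^{2i}$ is a polynomial in $y$ of degree $m+O(i)=O(m)$. This polynomial vanishes at the points belonging to $(x,\Gamma)$, of which there are at least $N/K^2$. By B\'ezout's theorem it vanishes on $\Gamma$.

Since $\Phi$ is irreducible and involves $y_2$, it is coprime to $F$. Eliminating $x_2$ by a resultant gives a nonzero $f(x_1,y)$ in the ideal $(F,\Phi)$, of degree $O(K^4N)\le\Delta$. Evaluating $f$ along the branch gives \eqref{eq:contact} wherever $\Phi_{x_2}(x,y)\ne0$, and hence on all of $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:sigma}
The field $\FF$ has characteristic $p>0$, and some power $\sigma$ of $p$ satisfies $\sigma\approx N$.
\end{lemma}

\begin{proof}
Let $L$ be the algebraic closure of $\Fb(a)$, where $a$ is transcendental. No curve $\Gamma$ occurring in $\cP$ has $y_1$ constant, because $\Phi_{y_2}\ne0$ at good points. So $\Gamma$ has a generic point $(a,b_\Gamma)\in L^2$, and distinct curves give distinct $b_\Gamma$.

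Choose one pair $(x,\Gamma)\in\cP$ for each curve, and let $S$ be the set of resulting points $(x_1,b_\Gamma)$. Then $|S|\gtrsim N^2$. The first coordinate takes at most $N$ values, each at most $dN$ times. So Lemma~\ref{lem:vanish} applies to $f(\cdot,a,\cdot)$ and gives $\sigma\approx N$. In particular $\sigma>1$.
\end{proof}

\subsection{A Frobenius equation}

\begin{lemma}\label{lem:G}
There is a nonzero polynomial $G(w,y_1,y_2)$, of degree $\lesssim1$ in $w$ and $\lesssim N$ in $y$, such that $G(x_1^\sigma,\cdot)$ vanishes on $\Gamma$ for all $(x,\Gamma)\in\cP$.
\end{lemma}

\begin{proof}
Put $m'=\min\{m,\sigma\}$, $T=\lceil4\Delta/m'\rceil\lesssim1$, and $n=\sigma T$. Consider the polynomials
\[
h(x_1,y)=\sum_{i<m'}x_1^iG_i(x_1^\sigma,y),
\]
where each $G_i$ has degree less than $T$ in $w$ and less than $n$ in each of $y_1,y_2$. They form a space of dimension $m'Tn^2\ge4\Delta n^2$. It lies in the space of polynomials of degree less than $n$ in each variable, where the multiples of $f$ have codimension at most $3\Delta n^2$. So some nonzero $h$ is a multiple of $f$.

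For $(x,\Gamma)\in\cP$ and $y\in\Gamma$, equation \eqref{eq:contact} and the identity $(x_1+u)^\sigma=x_1^\sigma+u^\sigma$ give
\[
\sum_{i<m'}(x_1+u)^iG_i(x_1^\sigma,y)\equiv0\pmod{u^{m'}}.
\]
The left side has degree less than $m'$ in $u$, so every $G_i(x_1^\sigma,y)$ is zero. Take $G$ to be a nonzero $G_i$.
\end{proof}

\begin{lemma}\label{lem:frob}
There are a power $q\approx N$ of $p$, a polynomial $R$ in two variables of degree $\lesssim1$, and $\gtrsim N$ elements $a\in A_1$ such that $R$ vanishes at $(a,a^q)$ and neither of its partial derivatives does.
\end{lemma}

\begin{proof}
We use the Schwartz--Zippel lemma with multiplicities~\cite{DKSS}: the multiplicities of a nonzero polynomial in two variables of degree $D$ on a grid $B^2$ sum to at most $D|B|$. Apply it to $G$, as a polynomial in $y$ over $\Fb(w)$, with $B=B_1\cup B_2$. The multiplicities sum to $\lesssim N^2$. Each $y$ occurs in at most $dN$ points of $I$. So for a suitable $M\lesssim1$, at least half of the points of $I$ have $y$ of multiplicity at most $M$. Fix such a $y$ that occurs in $\gtrsim N$ points $\zeta=(x,y)$ of $I$.

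Write $k=j^*$. By the dual of Lemma~\ref{lem:good}(a), we may keep $\gtrsim N$ of these points with a common value of $\theta(v)=\sum_{i<k}c_i^*(\zeta)v^i$. Expand
\[
G\bigl(w,\,y_1+v,\,y_2+\theta(v)+v^kt\bigr)=v^eG_0(w,t)+(\text{higher powers of }v),\qquad G_0\ne0.
\]
The polynomial $G(w,y_1+v,y_2+\theta(v)+v')$ contains a monomial of degree at most $M$ in $(v,v')$. Hence $e\le kM$, and $G_0$ has degree at most $e/k\le M$ in $t$. For each of our points $\zeta$, the branch of the dual curve at $y$ is obtained by substituting for $t$ a power series with constant term $c_k^*(\zeta)$. By Lemma~\ref{lem:G}, the coefficient of $v^e$ then gives
\[
G_0(x_1^\sigma,c_k^*(\zeta))=0.
\]

Some irreducible factor $Q(t,x_1)$ of $Q_y^*$ vanishes at $(c_k^*(\zeta),x_1)$ for $\gtrsim N$ of the points. It involves both variables, because each value of $c_k^*$ or of $x_1$ is taken $O(1)$ times. So $Q$ is coprime to $G_0$. Eliminating $t$ gives a nonzero $R_0$ of degree $\lesssim1$ with $R_0(a,a^\sigma)=0$ for $\gtrsim N$ elements $a\in A_1$.

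By pigeonholing we may assume that $R_0$ is irreducible. It then involves both variables. Write $R_0(x_1,w)=R^{[\rho]}(x_1^\rho,w^{\rho'})$, where $\rho,\rho'\le\deg R_0$ are powers of $p$, and $R$ is irreducible with both partial derivatives nonzero. Taking $\rho$-th roots gives $R(a,a^q)=0$ with $q=\sigma\rho'/\rho\approx N$. Finally, by B\'ezout's theorem, a partial derivative of $R$ vanishes at only $\lesssim1$ points of the curve $R=0$.
\end{proof}

\subsection{Finding the subfield}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Delete the elements of $A_1$ that occur in fewer than $N^2/2K$ grid points of $Z$. Apply Lemma~\ref{lem:frob} to the resulting grid, and replace $A_1$ by the subset that it provides. There are still $\gtrsim N^3$ grid points on $Z$. Do the same for $A_2$, exchanging $x_1$ and $x_2$. We may thus assume that for $i=1,2$ all elements of $A_i$ satisfy the conclusion of Lemma~\ref{lem:frob}, with some $R_i$ and $q_i\approx N$. Put $q=\max\{q_1,q_2\}$ and $e_i=q/q_i\lesssim1$.

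For each $y\in B_1\times B_2$, consider the following equations in $(x_1,x_2,w_1,w_2)$:
\[
\Phi(x,y)=R_1(x_1,w_1)=R_2(x_2,w_2)=0,\qquad\Phi^{[q]}(w_1^{e_1},w_2^{e_2},y_1^q,y_2^q)=0.
\]
Every good grid point $\zeta=(x,y)$ gives a solution, with $w_i=x_i^{q_i}$. By B\'ezout's theorem there are $\lesssim1$ isolated solutions for each $y$. So $\gtrsim N^3$ good grid points give solutions that are not isolated. We consider only these points.

Near such a solution, the first three equations define a smooth curve. It is parametrized by
\[
\bigl(x_1+u,\ x_2+\gamma_\zeta(u),\ x_1^{q_1}+\phi_1(u),\ x_2^{q_2}+\phi_2(\gamma_\zeta(u))\bigr),
\]
where $\phi_i$ is the power series without constant term satisfying $R_i(x_i+u,x_i^{q_i}+\phi_i(u))=0$. The series $\phi_i$ depends only on $x_i$. The series $\phi_1,\phi_2,\gamma_\zeta$ all have nonzero linear terms. Since the solution is not isolated, the fourth equation holds along this curve. Uniqueness of the branch of $\Phi^{[q]}=0$ at $\zeta^q$ gives
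\[
\phi_2(\gamma_\zeta(u))^{e_2}=\gamma_\zeta^{[q]}\bigl(\phi_1(u)^{e_1}\bigr).
\]
Comparing orders of vanishing, we get $e_1=e_2$, so both equal $1$. Therefore
\begin{equation}\label{eq:conj}
\phi_2\circ\gamma_\zeta=\gamma_\zeta^{[q]}\circ\phi_1.
\end{equation}

By Lemma~\ref{lem:good}(a), there are $\gtrsim N$ of our points with the same $x$ and the same $c_1,\dots,c_{j-1}$. Subtract the equations \eqref{eq:conj} for two of them, $\zeta$ and $\zeta'$. The coefficient of $u^j$ gives
\[
\phi_2'(0)\bigl(c_j(\zeta)-c_j(\zeta')\bigr)=\phi_1'(0)^j\bigl(c_j(\zeta)-c_j(\zeta')\bigr)^q.
\]
By Lemma~\ref{lem:good}(c), $c_j$ takes $\gtrsim N$ values on these points. Fix $\zeta_0,\zeta_1$ with different values. Then
\[
\tau(\zeta)=\frac{c_j(\zeta)-c_j(\zeta_0)}{c_j(\zeta_1)-c_j(\zeta_0)}
\]
satisfies $\tau^q=\tau$, and it lies in $\FF$ by Lemma~\ref{lem:degree}. So the field $\FF\cap\FF_q$ has $\gtrsim N$ elements. This exceeds $\sqrt q$, and hence $\FF_q\subset\FF$.

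By Lemma~\ref{lem:good}(b), the points $(y_1,\tau(\zeta))\in B_1\times\FF_q$ lie on a curve of degree $O(1)$. Each value of either coordinate is taken $O(1)$ times. So some component contains $\gtrsim N$ of these points, and it is a correspondence.
\end{proof}

\section{Surfaces, polynomials, and varieties}\label{sec:deduce}

\subsection{Surfaces}

The reduction to curves follows Elekes and Szab\'o~\cite{ES}. We use Hrushovski's group configuration theorem, which holds in every characteristic (see~\cite{EH} and~\cite[Chapter 5]{Pil}).

\begin{theorem}[Group configuration]\label{thm:config}
Let $x,y,z,x',y',e$ be elements of an extension of $\Fb$. Suppose that each of the triples
\[
\{x,y,z\},\quad\{x',y',z\},\quad\{x,x',e\},\quad\{y,y',e\}
\]
is algebraically dependent over $\Fb$, and that all other triples of these six elements are independent. Then the locus of $(x,y,z)$ comes from a group.
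\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ES}]
Suppose that $V$ does not come from a group. Delete the elements of $A_2$ that occur in fewer than $N/2K$ grid points of $V$. By Cauchy--Schwarz, there are $\gtrsim N^3$ grid points on
\[
W=\{(x,y,x',y',z):(x,y,z),(x',y',z)\in V\}.
\]
The fibers of $W$ over $z$ have dimension at most $2$. So $\gtrsim N^3$ of these points lie on one three-dimensional component, along which $z$ is not constant. At its generic point, $(x,y,z)$ and $(x',y',z)$ are generic points of $V$ that are independent over $z$. Any three of $x,x',y,y'$ determine all five coordinates up to finitely many choices, and hence are independent.

Let $Z$ be the locus of $(x,x';y,y')$. It is a hypersurface of degree $O(1)$ whose equation involves all four variables. The surface $V$ contains $O(1)$ lines parallel to the $z$-axis, and they account for $O(N^2)$ grid points of $W$. Elsewhere $(x,y)$ determines $z$ up to $d$ choices. So $Z$ has $\gtrsim N^3$ points in $A_1^2\times A_2^2$.

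Suppose that $e\in\acl(x,x')\cap\acl(y,y')$ is transcendental. Since any three of $x,x',y,y'$ are independent, $e$ is not algebraic over any one of them. Thus in each of the four triples in Theorem~\ref{thm:config}, every element is algebraic over the other two. It follows that all six elements are algebraic over any other triple, so the other triples are independent. Then $V$ comes from a group, a contradiction. Hence $Z$ is nondegenerate.

Theorem~\ref{thm:main} gives a subfield $\FF_{q_2}\subset\FF$ with $q_2\approx N$, and a correspondence $\Gamma_2$ relating $\gtrsim N$ elements of $A_2$ to $\FF_{q_2}$. Keep only these elements. Because of the initial deletion, $V$ still has $\gtrsim N^2$ grid points. Repeat the argument for $A_1$ and $A_3$. Each remaining grid point $a$ is now related by $\Gamma_1,\Gamma_2,\Gamma_3$ to some $t\in\FF_{q_1}\times\FF_{q_2}\times\FF_{q_3}$, and this relation has $O(1)$ choices in each direction.

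The points $t$ lie on the image of $V$ under the correspondences. So $\gtrsim N^2$ of them lie on an irreducible surface $V'=\{\Psi=0\}$ of degree $O(1)$. The polynomial $\Psi$ involves all three variables. Otherwise two coordinates of the related points $a$ would take only $O(N)$ pairs of values, and these lift to $O(N)$ grid points of $V$.

Say $q=q_1$ is the largest of the $q_i$. Our points $t$ are also zeros of
\[
\Psi^*(t)=\Psi^{[q]}\bigl(t_1,t_2^{q/q_2},t_3^{q/q_3}\bigr),
\]
which has degree $\lesssim1$. By the grid bound, $\Psi$ divides $\Psi^*$. The zero set of $\Psi^*$ is irreducible, since raising coordinates to powers of $p$ is a homeomorphism. So $\Psi^*$ is a constant times a power of $\Psi$. The degree in $t_1$ shows that this power is $1$, and then the degrees in $t_2,t_3$ show that $q_2=q_3=q$. Thus $\Psi^{[q]}$ is proportional to $\Psi$, which means that $V'$ is defined over $\FF_q$.
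\end{proof}

\subsection{Polynomials}

Tao~\cite{Tao} proved that, over an algebraically closed field of characteristic zero, a polynomial $f$ has the form \eqref{eq:special} whenever the map
\begin{equation}\label{eq:four}
(a,a',b,b')\mapsto\bigl(f(a,b),f(a,b'),f(a',b),f(a',b')\bigr)
\end{equation}
is not dominant.

\begin{proof}[Proof of Theorem~\ref{thm:ER}]
In characteristic zero, Tao's theorem applies whenever the Jacobian of \eqref{eq:four} vanishes identically. The polynomials $g,u,v$ can be taken of degree at most $d$. For fixed $d$ this implication is a first-order statement, so it also holds over $\Fb_p$ for $p\ge p_0(d)$. Smaller primes are handled by decreasing $c_d$.

Suppose that the surface $z=f(x,y)$ comes from a group, with $x,y,z$ interalgebraic with $g,h,g+h$ over $L$. Take copies $(a,g_1),(a',g_2)$ of $(x,g)$ and $(b,h_1),(b',h_2)$ of $(y,h)$, all independent over $L$. As $L$ is algebraically closed, each of the four combinations is conjugate over $L$ to $(x,g,y,h)$. So the values in \eqref{eq:four} are interalgebraic with the sums $g_i+h_j$, which are dependent. The Jacobian then vanishes, contrary to our hypothesis on $f$.

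Write $\max\{N,|f(A,B)|\}=MN$. Apply Theorem~\ref{thm:ES} to $A\times B\times f(A,B)$, with $MN$ in place of $N$ and $K=\max\{M^2,K_0(d)\}$. Either $K^C>MN$, or case (b) holds and $p\le K^CMN$. In both cases $K^{C+1}\ge\min\{N,p/N\}$. This proves the theorem if $K=M^2$. Otherwise $\min\{N,p/N\}=O(1)$, and the trivial bound $|f(A,B)|\ge N/d$ suffices.
\end{proof}

\subsection{Varieties}

The following lemma reduces hypersurfaces to families of plane curves. It holds over any algebraically closed base field.

\begin{lemma}\label{lem:sweep}
Let $(x,y)$ be a generic point of an irreducible hypersurface whose equation involves every variable, where $x=(x_1,\dots,x_k)$, $k\ge2$, and $y$ is nonempty. For $i<k$, let $z_i$ be the tuple $x$ with $x_i$ and $x_k$ omitted. If $\acl(x)\cap\acl(y,z_i)\ne\acl(z_i)$ for every $i<k$, then $\acl(x)\cap\acl(y)\ne\Fb$.
\end{lemma}

\begin{proof}
Let $H$ be the locus of $x$ over $\acl(y)$. Let $X_i(x)\subset H$ be the locus of $x$ over $\acl(y,z_i)$. As in the proof of Lemma~\ref{lem:criterion}, the hypothesis implies that the curve $X_i(x)$ is defined over $\acl(x)$. The same holds for every generic point of $H$ over $\acl(y)$.

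Put $x^{(0)}=x$. For $i=1,\dots,k-1$, let $x^{(i)}$ be a generic point of $X_i(x^{(i-1)})$ over $y$ and all earlier points. Each $x^{(i)}$ is generic in $H$ over $\acl(y)$. The first $k-1$ coordinates of $x^{(k-1)}$ are independent over $(x,y)$, so its locus over $\acl(x,y)$ is $H$. Its transcendence degree over $\acl(x)$ is at most $k-1$, since each step adds at most one. So its locus over $\acl(x)$ is also $H$. Thus $H$ is defined over both $\acl(x)$ and $\acl(y)$. It is not defined over $\Fb$, because $\dim x=k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Assume that the required subfield and correspondence do not exist. We show that $V$ is modular.

First let $V=\{\Phi(x,y)=0\}$ be a hypersurface whose equation involves every variable, where $x$ and $y$ are nonempty tuples. We claim that $\acl(x)\cap\acl(y)\ne\Fb$ at the generic point. This is clear if either tuple has length one, so suppose otherwise. As in Section~\ref{sec:setup}, we may assume that all partial derivatives of $\Phi$ are nonzero. Choose pairs of coordinates $x'\subset x$ and $y'=(y_1',y_2')\subset y$, and let $z$ consist of the other coordinates.

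Suppose that the locus of $(x',y')$ over $\acl(z)$ is nondegenerate. By Lemma~\ref{lem:criterion} over $\acl(z)$, the coordinate $y_1'$ is algebraic over $\Fb(z,x',c_j)$ for some $j\le d^2$, by a relation of degree $O(1)$. Discard the grid points at which its leading coefficient or a partial derivative of $\Phi$ vanishes. For some value of $z$, some three-dimensional component $Z$ of the corresponding slice contains $\gtrsim N^3$ of the remaining points. The equation of $Z$ has four nonzero partial derivatives, and on $Z$ the coordinate $y_1'$ is algebraic over $\Fb(x',c_j)$. So $Z$ is nondegenerate by Lemma~\ref{lem:criterion}, and Theorem~\ref{thm:main} contradicts our assumption.

Hence all these generic slices are degenerate. For each pair $x'$, apply Lemma~\ref{lem:sweep} to $(y,x')$ over the algebraic closure of the other coordinates of $x$. This verifies the hypothesis of Lemma~\ref{lem:sweep} for $(x,y)$, and the claim follows.

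Now let $V$ be arbitrary. Any coordinate projection $V'$ of $V$ has $\gtrsim N^{\dim V'}$ grid points, because the fibers have $O(N^{\dim V-\dim V'})$ grid points outside a proper subvariety of $V$ of degree $O(1)$. So the claim applies to the projections of $V$ that are hypersurfaces.

Let $x,y$ be subtuples of the generic point, and put $E=\acl(x)\cap\acl(y)$. We may assume that each tuple is algebraically independent, and that $x_1,\dots,x_k$ is a transcendence basis for $x$ over $y$. Fix $i>k$. If $x_i\in\acl(y)$, put $e_i=x_i$. Otherwise apply the claim to the variables occurring in the irreducible relation among $x_1,\dots,x_k,x_i,y$. In either case we obtain a transcendental $e_i\in\acl(x_1,\dots,x_k,x_i)\cap\acl(y)$. Since $x_1,\dots,x_k$ are independent of $y$, the exchange property gives $x_i\in\acl(x_1,\dots,x_k,e_i)$. So $x$ has transcendence degree $k$ over $E$, and
\[
\dim E=\dim x-k=\dim x+\dim y-\dim(x,y).\qedhere
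\]
\end{proof}

\end{document}
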